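\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rin}{\mathrm{in}}
\newcommand{\rout}{\mathrm{out}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}

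\begin{document}

\title{Unit conormal bundles classify embeddings in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $K$ be a closed $k$-dimensional manifold and let $2n\geq 3k+4$. We prove that two embeddings of $K$ into $\R^n$ are smoothly isotopic if and only if their unit conormal bundles are joined by a Legendrian isotopy which commutes up to homotopy with the projections to $K$. The bound on $n$ is sharp. For Legendrian isotopies subject to no condition, we prove in the same range that the unit conormal bundle determines the tubular neighborhood up to isotopy, provided that there is a normal vector field and the Whitehead group vanishes. Both results come from an invariance theorem, valid in every dimension, for the stable $\Z/2$-equivariant homotopy class of the Gauss map. We prove it by applying the multiplicative norm to the Guillermou--Kashiwara--Schapira kernel with coefficients in spectra.
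\end{abstract}

\section{Introduction}

\noindent
\textbf{Backgrounds.}
A closed submanifold $K$ of $\R^n$ determines a Legendrian submanifold $\Lambda_K$ of the unit cotangent bundle $U^*\R^n$. This is its \textit{unit conormal bundle}, formed by the unit covectors along $K$ which annihilate $TK$. An isotopy of $K$ lifts to a Legendrian isotopy of $\Lambda_K$, so Legendrian invariants of $\Lambda_K$ are invariants of $K$ (see \cite{EE}). The basic problem is the converse: \textit{does the Legendrian isotopy class of $\Lambda_K$ determine the isotopy class of $K$?}

For knots in $\R^3$, Shende \cite{S} and Ekholm--Ng--Shende \cite{ENS} showed that it does, up to mirror image. The ambiguity disappears for Legendrian isotopies which respect the meridian and the longitude.

In higher dimensions, earlier work gives obstructions to Legendrian isotopy. The integral group ring of $\pi_1(\R^n\setminus K)$ is an invariant of $\Lambda_K$ by \cite[Theorem 7]{S}. Asplund \cite{Asp} distinguished certain knots of codimension $2$ by means of chains on the based loop space of the complement. In codimension at least $4$, Okamoto \cite{O} showed that a coproduct on $H_*(K\times K,\Delta_K;\Z/2)$ is an invariant, and used it to distinguish a family of pairs modeled on the Hudson torus. We know of no earlier theorem which, for general $K$ and $n>3$, produces a smooth isotopy from a Legendrian one.

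Embeddings of a $k$-manifold $K$ into $\R^n$ have a general classification in the \textit{metastable range} $2n\geq 3k+4$. Write $\tilde K=(K\times K)\setminus\Delta_K$. Haefliger \cite{H3} proved that in this range an embedding $f$ is determined up to isotopy by the $\Z/2$-equivariant homotopy class of its \textit{Gauss map}
\[
\gamma_f\colon \tilde K\to\R^n\setminus\{0\}\colon (q,q')\mapsto f(q)-f(q').
\]
It is not evident that a Legendrian isotopy should preserve this class. The front acquires double points during the isotopy, so no Gauss map is defined at intermediate times. Also, the induced equivalence of sheaf categories does not preserve tensor products, as pointed out in \cite{S}.

\medskip
\noindent
\textbf{Main results.}
For an embedding $f\colon K\to\R^n$, put $\Lambda_f=\Lambda_{f(K)}$ and let $p_f\colon\Lambda_f\to K$ be the projection. A Legendrian isotopy from $\Lambda_{f_0}$ to $\Lambda_{f_1}$ gives a diffeomorphism $\varphi\colon\Lambda_{f_0}\to\Lambda_{f_1}$, well defined up to isotopy. We say that the Legendrian isotopy \textit{covers the identity} if $p_{f_1}\circ\varphi$ is homotopic to $p_{f_0}$. This condition plays the role of the condition on the meridian and the longitude in \cite{S,ENS}.

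\begin{thm}[Theorem \ref{thm-marked}, Proposition \ref{prop-sharp}]\label{thm-1}
Let $K$ be a closed manifold of dimension $k\geq1$ and let $2n\geq 3k+4$. Two embeddings $f_0,f_1\colon K\to\R^n$ are isotopic if and only if there is a Legendrian isotopy from $\Lambda_{f_0}$ to $\Lambda_{f_1}$ which covers the identity. The statement is false for $K=S^{4l-1}$ and $n=6l$ ($l\geq1$), where $2n=3k+3$.
\end{thm}

Here $K$ need not be connected, orientable or simply connected.

If no condition is placed on $\varphi$, the most that $\Lambda_K$ can determine is the tubular neighborhood of $K$. Indeed, the Reeb flow carries $\Lambda_K$ to the outward conormal of this neighborhood.

\begin{thm}[Theorem \ref{thm-unmarked}]\label{thm-2}
Let $K_0,K_1\subset\R^n$ be closed submanifolds of dimension $k\geq1$, where $2n\geq3k+4$. Assume that $K_0$ has a nowhere vanishing normal vector field, and that the fundamental group of each component of $K_0$ has trivial Whitehead group. Then $\Lambda_{K_0}$ is Legendrian isotopic to $\Lambda_{K_1}$ if and only if the closed tubular neighborhoods of $K_0$ and $K_1$ are ambient isotopic.
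\end{thm}

The normal vector field exists automatically if $K_0$ is stably parallelizable (Lemma \ref{lem-normal}). In several cases the submanifold itself is recovered.

\begin{cor}[Subsection \ref{subsec-examples}]\label{cor-1}
Let $k\geq1$ and $2n\geq3k+4$. Let $K$ be a closed connected flat or hyperbolic $k$-manifold, or a finite disjoint union of $k$-spheres. Two submanifolds of $\R^n$ diffeomorphic to $K$ are isotopic if and only if their unit conormal bundles are Legendrian isotopic.

In particular, the Legendrian isotopy classes of unit conormal bundles of links $S^k\sqcup S^k\subset\R^n$ correspond bijectively to the elements of the stable stem $\pi^s_{2k-n+1}$, taken up to sign.
\end{cor}

These results rest on the following theorem, which has no restriction on dimension or codimension. For a compact domain $N\subset\R^n$, let $\Lambda^+_N$ be the outward unit conormal of $\partial N$. We identify it with $\partial N$.

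\begin{thm}[Theorem \ref{thm-gauss}]\label{thm-3}
Let $N_0,N_1\subset\R^n$ ($n\geq 2$) be compact domains with connected complements. Let $\varphi\colon\partial N_0\to\partial N_1$ be induced by a Legendrian isotopy from $\Lambda^+_{N_0}$ to $\Lambda^+_{N_1}$. Then the two maps
\[
(x,x')\mapsto x-x',\qquad (x,x')\mapsto\varphi(x)-\varphi(x')
\]
from $\tilde{\partial N_0}$ to $\R^n\setminus\{0\}$ are stably $\Z/2$-equivariantly homotopic, in the sense of Subsection \ref{subsec-difference}.
\end{thm}

The idea of the proof is as follows. We replace the homotopy of fronts by a family of stable cohomotopy classes $e(x,y)$ on $\R^n\times\R^n$, which deforms the Thom class of the diagonal. The Gauss map is encoded in a symmetric null-homotopy of $e(x,y)e(x,y')$ on $\{y\neq y'\}$. Our class is a product $e(x,y)=a(x,y)a'(x,y)$ of sections of two sheaves of spectra, and we show that $a(x,y)a'(x,y')$ is null-homotopic on $\{y\neq y'\}$. Since
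\[
e(x,y)\,e(x,y')=\bigl(a(x,y)\,a'(x,y')\bigr)\cdot\bigl(a(x,y')\,a'(x,y)\bigr),
\]
multiplying this null-homotopy by its transpose gives a symmetric one. At the end of the isotopy, and for $y\in\partial N_1$, we push the support of $e$ into a neighborhood of the graph of $\varphi^{-1}$. We then check that our null-homotopy agrees with the one given by the supports.

\medskip
\noindent
\textbf{Possible extension.}
We do not know whether the two assumptions on $K_0$ in Theorem \ref{thm-2} can be removed. Below the metastable range, we prove a necessary condition for Legendrian isotopy (Proposition \ref{prop-reembed}), but no classification.

\medskip
\noindent
\textbf{Relation to earlier methods.}
The use of the kernel of \cite{GKS} for this problem is due to Shende \cite{S}, who also suggested working over the sphere spectrum. Lemma \ref{lem-Phi} and Proposition \ref{prop-local} are variants of his arguments on local systems and their peripheral restrictions. Measuring double points by an equivariant square is the idea behind the geometric Hopf invariant of Crabb and Ranicki \cite{CR}. The passage to path spaces in Appendix \ref{subsec-A1} is the standard device of Dax \cite{D} and Hatcher--Quinn \cite{HQ}. The new ingredient is the factorization of $e$ and the null-homotopy obtained from it.

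\medskip
\noindent
\textbf{Organization of paper.}
Section \ref{sec-gauss} gives a criterion, in terms of sheaves, for two Gauss maps to be stably homotopic. Section \ref{sec-sheaf} verifies the criterion for a Legendrian isotopy and proves Theorem \ref{thm-3}. Section \ref{sec-main} deduces the other results. Two lemmas from stable homotopy theory are proved in Appendix \ref{appendix}.

\medskip
\noindent
\textbf{Notations and conventions.}
\begin{itemize}
\item Manifolds, embeddings and isotopies are smooth. A \textit{domain} is a submanifold of codimension $0$ with boundary which is closed as a subset. Vectors and covectors of $\R^n$ are identified by the Euclidean metric.
\item Sheaves take values in the $\infty$-category of spectra. We write $\Sp$ for the constant sheaf of the sphere spectrum, and $S^V$ for the local system of sphere spectra of a vector bundle $V$. A \textit{section} of $F$ is a point of $\Omega^\infty\Gamma(F)$.
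\item For a locally closed subset $D$, the sheaf $F_D$ is the extension by zero of $F|_D$, and $\Gamma(D;F)=\Gamma(D;F|_D)$. The symbols $\Gamma_c$ and $\Gamma_V$ denote sections with compact support and with support in $V$.
\end{itemize}

\section{Gauss maps and norms of sheaves}\label{sec-gauss}

\subsection{The difference class}\label{subsec-difference}

Let $Z$ be a manifold with a free involution and let $\bar Z$ be the quotient. Let $\zeta$ be the vector bundle on $\bar Z$ associated to $\R^n$ with the involution $-1$. Equivariant maps $Z\to\R^n\setminus\{0\}$ are the same as nowhere vanishing sections of $\zeta$. Put
\[
\h(Z)=\pi_1\Gamma(\bar Z;S^\zeta).
\]
A nowhere vanishing section $\gamma$ gives a path $(s\gamma)_{s\in[0,\infty]}$ from the zero section to the base point. Two such paths form a loop, whose class we denote by $d(\gamma_0,\gamma_1)\in\h(Z)$. This class is natural in $Z$ and invariant under homotopies, and
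\[
d(\gamma_0,\gamma_1)+d(\gamma_1,\gamma_2)=d(\gamma_0,\gamma_2).
\]
We call $\gamma_0$ and $\gamma_1$ \textit{stably $\Z/2$-equivariantly homotopic} if $d(\gamma_0,\gamma_1)=0$.

\begin{lem}\label{lem-freudenthal}
If $\dim Z\leq2n-4$ and $d(\gamma_0,\gamma_1)=0$, then $\gamma_0$ and $\gamma_1$ are equivariantly homotopic.
\end{lem}

\begin{proof}
The space of paths from $0$ to the base point in $\Omega^\infty\Sigma^\infty S^n$ is equivalent to $\Omega^\infty\Sigma^\infty S^{n-1}$. Under this equivalence, the map sending $v\in S^{n-1}$ to the path $(sv)_s$ is the stabilization map, which is $(2n-3)$-connected. Hence it induces a bijection on homotopy classes of sections over $\bar Z$.
\end{proof}

We will use two theorems of Haefliger.

\begin{thm}\label{thm-haefliger}
Let $K$ be a closed $k$-manifold and let $2n\geq3k+4$.
\begin{enumerate}
\item[(i)] \cite{H3} Two embeddings $K\to\R^n$ with equivariantly homotopic Gauss maps are isotopic.
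\item[(ii)] \cite{H1} Two homotopic embeddings of $K$ into an $n$-manifold without boundary are isotopic if they are homotopy equivalences.
\end{enumerate}
\end{thm}

\subsection{The square of a stable cohomotopy class}\label{subsec-square}

Consider a double covering with deck transformation $T$, and a sheaf $G$ on the total space. The symmetry of the tensor product makes $G\otimes T^*G$ equivariant, so it descends to a sheaf $\Nm(G)$ on the base, the \textit{norm} of $G$. The functor $\Nm$ is symmetric monoidal, commutes with base change and sends $0$ to $0$. There is a symmetric monoidal natural equivalence $\Nm(T^*G)\simeq\Nm(G)$. Applied to sections, $\Nm$ gives a map of pointed spaces $\Omega^\infty\Gamma(G)\to\Omega^\infty\Gamma(\Nm G)$.

Put $X=\R^n$ and let $M$ be a closed manifold. Let $Z\subset\tilde M$ be the complement of an invariant open tubular neighborhood of the diagonal, so that $\h(Z)=\h(\tilde M)$. Let $\pr_1,\pr_2\colon X\times Z\to X\times M$ be the two projections. We take norms along $X\times Z\to X\times\bar Z$. The linear isomorphism
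\begin{equation}\label{eq-linear}
(u,u')\mapsto\bigl(\tfrac12(u+u'),\,u-u'\bigr)
\end{equation}
identifies $\Nm(\Sigma^n\Sp)$ with $\Sigma^nS^\zeta$. Define
\[
\cP=\Omega^\infty\Gamma_c(X\times M;\Sigma^n\Sp),\qquad
\cR=\Omega^\infty\Gamma_c(X\times\bar Z;\Sigma^nS^\zeta)\simeq\Omega^\infty\Gamma(\bar Z;S^\zeta),
\]
and
\[
Q\colon\cP\to\cR\colon e\mapsto\Nm(\pr_1^*e).
\]
Let $\cE$ be the homotopy fiber of $Q$ over $0$. The group $\pi_1\cR=\h(Z)$ acts on $\pi_0\cE$.

A continuous map $j\colon M\to X$ gives a point $[j]\in\cP$, represented by $(x,m)\mapsto j(m)-x\in S^n$. Suppose that $j$ is an embedding. Choose $\kappa>0$ with $|j(m)-j(m')|>2\kappa$ on $Z$, and put
\[
V_j=\{(x,m)\in X\times M\mid |x-j(m)|\leq\kappa\}.
\]
If a sheaf $G$ is supported in $V_j$, then $\Nm(\pr_1^*G)=0$. The natural map $\Gamma_{V_j}(X\times M;\Sigma^n\Sp)\to\Gamma_c(X\times M;\Sigma^n\Sp)$ is an equivalence. Thus every $e\in\cP$ lifts canonically to a section of a sheaf supported in $V_j$, and this gives a null-homotopy of $Q$. We denote the resulting section of $\cE\to\cP$ by
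\[
\sigma_j\colon\cP\to\cE.
\]

\begin{lem}\label{lem-criterion}
Let $j_0,j_1\colon M\to X$ be embeddings and let $e\in\cP$. If $\sigma_{j_0}([j_0])$ and $\sigma_{j_1}(e)$ lie in the same component of $\cE$, then $d(\gamma_{j_0},\gamma_{j_1})=0$.
\end{lem}

\begin{proof}
Let $j_t$ be the linear homotopy from $j_0$ to $j_1$. The points $e$, $[j_0]$ and $[j_1]$ lie in one component of $\cP$, so we may assume $e=[j_1]$. Since $Q$ is null-homotopic, $\h(Z)$ acts freely on $\pi_0\cE$. Hence the following loop in $\cR$ is trivial: the path $Q([j_t])$, closed up at its ends by the null-homotopies in $\sigma_{j_0}([j_0])$ and $\sigma_{j_1}([j_1])$.

By (\ref{eq-linear}), the point $Q([j_t])$ is represented by
\[
(x,m,m')\mapsto\bigl(\tfrac12(j_t(m)+j_t(m'))-x,\ j_t(m)-j_t(m')\bigr).
\]
The first coordinate realizes the suspension isomorphism. Therefore $Q([j_t])$ is the section $j_t(m)-j_t(m')$ of $S^\zeta$. For $t=0,1$, the representative avoids the origin, and the null-homotopy given by supports is the one in the contractible complement of the origin in $S^{2n}$. It can be taken to scale the second coordinate to infinity. So the loop represents $d(\gamma_{j_0},\gamma_{j_1})$.
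\end{proof}

\subsection{Factorizations}

For sheaves $G,G'$ on $X\times M$, write $G\boxtimes G'=\pr_1^*G\otimes\pr_2^*G'$. We use the same notation for sections and morphisms.

\begin{defi}\label{def-factorization}
A \textit{factorization} on $M$ consists of:
\begin{itemize}
\item compactly supported sheaves $G,G'$ on $X\times M$ with sections $g,g'$;
\item a morphism $\mu\colon G\otimes G'\to\Sigma^n\Sp$;
\item a null-homotopy $h$ of the section $g\boxtimes g'$ of $G\boxtimes G'$ on $X\times Z$.
\end{itemize}
\end{defi}

A factorization determines a point of $\cE$ as follows. Put $e=\mu(g\otimes g')\in\cP$. Since $\pr_2=\pr_1\circ T$, we have
\begin{equation}\label{eq-norm}
\Nm(G\boxtimes G')\simeq\Nm(\pr_1^*G)\otimes\Nm(T^*\pr_1^*G')\simeq\Nm\bigl(\pr_1^*(G\otimes G')\bigr).
\end{equation}
This equivalence carries $\Nm(g\boxtimes g')$ to $\Nm(\pr_1^*(g\otimes g'))$. Hence the image of $\Nm(h)$ under $\Nm(\pr_1^*\mu)$ is a null-homotopy of $Q(e)$.

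\begin{lem}\label{lem-factorization}
\begin{enumerate}
\item[(i)] Given the data of Definition \ref{def-factorization} over $X\times M\times[0,1]$, the restrictions to $0$ and $1$ determine the same component of $\cE$.
\item[(ii)] Let $u\colon B\to G$ and $u'\colon B'\to G'$ be morphisms. The factorizations
\[
(B,B',b,b',\mu\circ(u\otimes u'),h)\quad\text{and}\quad(G,G',ub,u'b',\mu,(u\boxtimes u')h)
\]
determine the same component of $\cE$.
\item[(iii)] If $G\otimes G'$ is supported in $V_j$ for an embedding $j$, then the factorization determines the component of $\sigma_j(e)$.
\end{enumerate}
\end{lem}

\begin{proof}
The spaces $\cP$, $\cR$ and $\cE$ are unchanged when the parameter interval is added, which gives (i). Assertion (ii) is the naturality of (\ref{eq-norm}). In (iii), the morphism $\mu$ factors through the sheaf of sections of $\Sigma^n\Sp$ with support in $V_j$. The norm of that sheaf is zero, so the null-homotopy of $Q(e)$ is the one defining $\sigma_j(e)$.
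\end{proof}

\section{Invariance of the Gauss map under Legendrian isotopy}\label{sec-sheaf}

\subsection{Preliminaries on microsupport}

We use the microsupport $\ms(F)$ of \cite{KS}. The constant sheaf on the interior of a domain is microsupported along the outward conormal, and the constant sheaf on the closed domain along the inward conormal. We need the following standard facts, from \cite[Section 5.4]{KS}. For their validity with coefficients in spectra, see \cite{RS}, \cite[Section 2]{JT} and \cite[Section 2]{Ku}.

\begin{enumerate}
\item[(S1)] A sheaf is locally constant if and only if its microsupport lies in the zero section. If $J$ is an open interval, a sheaf on $P\times J$ whose microsupport has zero $T^*J$-component is pulled back from $P$.
\item[(S2)] If $\ms(F)\cap-\ms(G)$ lies in the zero section, then $\ms(F\otimes G)\subset\ms(F)+\ms(G)$. The microsupport of a non-characteristic inverse image is contained in the pullback of the microsupport. If a projection $p$ is proper on the support of $F$, then $\ms(p_*F)$ consists of covectors whose pullback by $p$ lies in $\ms(F)$ at some point of the fiber.
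\item[(S3)] Let $D=\{f_1\leq0,\dots,f_r\leq0\}$ be a domain with corners. Its outward conormals at a point are the nonzero combinations, with non-negative coefficients, of the differentials of those $f_i$ which vanish there. If none of them lies in $\ms(F)$, then the restriction $\Gamma(O\cap D;F)\to\Gamma(O\cap\Int D;F)$ is an equivalence for every open set $O$.
\end{enumerate}
Statement (S3) is \cite[Proposition 5.4.14(ii)]{KS} for the constant sheaf on $\Int D$.

\begin{lem}\label{lem-family}
Let $F$ be a sheaf on a product $P\times Y$ of manifolds, and let $D\subset P\times Y$ be a smooth family of domains $D_p\subset Y$. Assume the following:
\begin{itemize}
\item The intersection of $D$ with the support of $F$ is proper over $P$.
\item Every nonzero covector in $\ms(F)$ has nonzero $T^*Y$-component. Over $p\in P$, this component is never an outward conormal of $D_p$.
\end{itemize}
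Then the direct image of $F_D$ on $P$ is locally constant, with stalks $\Gamma(\{p\}\times D_p;F)$.
\end{lem}

\begin{proof}
Write $D=\{f\leq0\}$. By (S2), the microsupport of $F_D$ is contained in $\ms(F)-\R_{\geq0}\,df$ along $\partial D$, and in $\ms(F)$ over $\Int D$. No nonzero covector in these sets has zero $T^*Y$-component. The claim follows from (S1), (S2) and proper base change.
\end{proof}

\subsection{Two kernels and a null-homotopy}

Let $X$ and $Y$ be copies of $\R^n$. Fix a compactly supported contact isotopy $(\vartheta_t)_{t\in\R}$ of $U^*\R^n$ with $\vartheta_0=\mathrm{id}$, and a bounded open interval $J\supset[0,1]$. We also write $\vartheta_t$ for the homogeneous lift to the nonzero covectors, and $H_t$ for its homogeneous Hamiltonian. The following theorem is \cite[Theorem 3.7, Propositions 3.2 and 3.12]{GKS}. For coefficients in spectra, see \cite[Section 3.2]{Ku}.

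\begin{thm}\label{thm-GKS}
There is a sheaf $A$ on $X\times Y\times J$ whose restriction $A_0$ to $t=0$ is $\Sp_\Delta$, and whose nonzero microsupport is contained in
\[
\mathcal{G}=\{(x,-\xi;\,y,\eta;\,t,-H_t(y,\eta))\mid(y,\eta)=\vartheta_t(x,\xi)\}.
\]
Each restriction $A_t$ is invertible under convolution, with inverse the kernel of the inverse isotopy. Convolution with $A_t$ in the variable $x$ transforms nonzero microsupports by $\vartheta_t$.
\end{thm}

Let $A'$ be the sheaf given by the same theorem for the conjugate of $\vartheta_t$ by the fiberwise antipodal map. Its nonzero microsupport is contained in $-\mathcal{G}$. For large $R$, both sheaves are locally constant on $\{|x-y|>R\}$, and they vanish there at $t=0$. So their supports are proper over $X\times J$ and over $Y\times J$.

Put
\[
L_{x,t}=\vartheta_t(U^*_x\R^n).
\]
The nonzero covectors of $\ms(A)$ over $(x,t)$ have their $T^*Y$-components in the cone over this Legendrian sphere. For $A'$, they lie in the opposite cone.

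\begin{lem}\label{lem-sections}
There are sections $a$ of $A$ and $a'$ of $A'$, and a morphism $\mu\colon A\otimes A'\to\Sigma^n\Sp$, with the following properties.
\begin{enumerate}
\item[(i)] The section $a$ trivializes the direct images of $A$ on $X\times J$ and on $Y\times J$. The same holds for $a'$ and $A'$.
\item[(ii)] At $t=0$, the section $\mu(a\otimes a')$ is the Thom class $(x,y)\mapsto y-x$ of the diagonal.
\end{enumerate}
\end{lem}

\begin{proof}
Every covector in $\mathcal{G}$ has $\xi\neq0$ and $\eta\neq0$. So the direct images in (i) are locally constant. The unit section of $\Sp_\Delta$ therefore extends to sections $a$ and $a'$ as required.

On $X\times X\times Y\times J$, take the tensor product of the pullbacks of $A$ by $(x,y,t)$ and of $A'$ by $(x',y,t)$. Let $F$ be its direct image on $X\times X\times J$. The tensor product is non-characteristic, because $x$ and $x'$ are independent variables. Its covectors have $T^*Y$-component $\eta-\eta'$ and $T^*J$-component $H_t(y,\eta')-H_t(y,\eta)$. The second vanishes when the first does. By (S1) and (S2), the sheaf $F$ is pulled back from $t=0$, where it is $\Sp_\Delta$.

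Restricting to $x=x'$ gives $p_!(A\otimes A')\simeq\Sp$, where $p\colon X\times Y\times J\to X\times J$ is the projection. Let $\mu\colon A\otimes A'\to p^!\Sp\simeq\Sigma^n\Sp$ be the adjoint morphism. At $t=0$, it is the class supported on the diagonal whose integral along $Y$ is $1$. This is (ii).
\end{proof}

Let $A\boxtimes A'$ be the sheaf on $X\times Y\times Y\times J$ obtained by tensoring the pullbacks of $A$ by $(x,y,t)$ and of $A'$ by $(x,y',t)$. This tensor product is non-characteristic, because $y$ and $y'$ are independent variables. By (S2), it has the following property.

\begin{itemize}
\item[($\bigstar$)] The $T^*(Y\times Y)$-component of a nonzero covector of $\ms(A\boxtimes A')$ over $(x,t)$ has the form $(\eta,-\eta')\neq0$. Each of $\eta$ and $\eta'$ is either zero or in the cone over $L_{x,t}$.
\end{itemize}

\begin{prop}\label{prop-vanishing}
We have $\Gamma(\{y\neq y'\};A\boxtimes A')=0$. In particular, $a\boxtimes a'$ has a null-homotopy $h$ on $\{y\neq y'\}$.
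\end{prop}

\begin{proof}
The Reeb flow of $U^*\R^n$ is $(y,u)\mapsto(y+su,u)$. The Reeb vector field is transverse to the contact distribution, so the composite of $\vartheta_t^{-1}$ with the projection to $\R^n$ has nonzero derivative along it. The spheres $L_{x,t}$ are the fibers of this composite. Since $\vartheta_t$ is compactly supported, there is $\epsilon_0>0$ such that no $L_{x,t}$ with $t\in J$ has a Reeb chord of length at most $\epsilon_0$.

For $0<\epsilon\leq\epsilon_0$, put $D_\epsilon=\{|y-y'|\geq\epsilon\}$. Its outward conormal at $(y,y')$ is spanned by $(u,-u)$, where $y'=y+\epsilon u$. If it were one of the components in ($\bigstar$), then $(y,u)$ and $(y',u)$ would both lie in $L_{x,t}$. They would be the ends of a Reeb chord of length $\epsilon$, which is impossible.

By Lemma \ref{lem-family}, the direct image of $(A\boxtimes A')_{D_\epsilon}$ on $X\times J$ is locally constant. It vanishes at $t=0$, so $\Gamma(D_\epsilon;A\boxtimes A')=0$. The interiors of the sets $D_\epsilon$ exhaust $\{y\neq y'\}$, and we take the limit as $\epsilon\to0$.
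\end{proof}

\subsection{The kernels at the end of the isotopy}

From now on, $N_0\subset X$ and $N_1\subset Y$ are compact domains with connected complements, $n\geq2$, and
\[
\vartheta_1(\Lambda^+_{N_0})=\Lambda^+_{N_1}.
\]
Let $\varphi\colon\partial N_0\to\partial N_1$ be the induced diffeomorphism, and let $C_i$ be the closure of the complement of $N_i$. Any Legendrian isotopy from $\Lambda^+_{N_0}$ to $\Lambda^+_{N_1}$ extends to such a contact isotopy.

Write $S_x$ and $S'_x$ for the restrictions of $A_1$ and $A'_1$ to $\{x\}\times Y$. With $p_X,p_Y$ the projections of $X\times Y$, put
\[
\Phi(G)=p_{X*}(A_1\otimes p_Y^*G),\qquad\Phi'(G)=p_{X*}(A'_1\otimes p_Y^*G).
\]
By Theorem \ref{thm-GKS}, these are equivalences from sheaves on $Y$ to sheaves on $X$. They and their inverses preserve compactness of supports. The functor $\Phi'$ transforms nonzero microsupports by $\vartheta_1^{-1}$, and $\Phi$ transforms them by the conjugate of $\vartheta_1^{-1}$ by the antipodal map.

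\subsubsection{Images of the constant sheaves}

\begin{lem}\label{lem-Phi}
The functor $\Phi$ carries local systems on $N_1$, extended by zero, to local systems on $N_0$, extended by zero. The sections $a$ and $a'$ induce equivalences
\[
\Phi(\Sp_{N_1})\simeq\Sp_{N_0},\qquad\Phi'(\Sp_{C_1})\simeq\Sp_{C_0}.
\]
\end{lem}

\begin{proof}
A sheaf whose nonzero microsupport lies in the inward conormal of $N_i$ is locally constant on $N_i$ and on its complement. The complement is connected and unbounded. So the compactly supported sheaves of this kind are exactly the local systems on $N_i$, extended by zero. Therefore $\Phi$ restricts to an equivalence between these categories for $i=1$ and $i=0$.

The morphism $\Sp\to\Sp_{N_i}$ is initial among the morphisms from $\Sp$ to objects of this category. Since $a$ gives $\Phi(\Sp)\simeq\Sp$, we obtain the first equivalence.

In the same way, the outward conormal singles out the local systems on $\Int N_i$, extended by zero. The morphism $\Sp_{\Int N_i}\to\Sp$ is terminal among the morphisms from such sheaves to $\Sp$, so it is preserved by $\Phi'$. Its cofiber is $\Sp_{C_i}$.
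\end{proof}

\subsubsection{Deformation of the boundary}

For $x\in\partial N_0$, the sphere $L_{x,1}$ meets $\Lambda^+_{N_1}$ at the single point over $\varphi(x)$. We remove this intersection by a small dent or bump in $N_1$.

Let $r\colon X\to\R$ be the signed distance to $\partial N_0$, negative in the interior of $N_0$. For $x$ in a collar of $\partial N_0$, let $\lambda(x)\in\partial N_0$ be the nearest point.

\begin{lem}\label{lem-dent}
Let $\rho>0$. For sufficiently small $\delta>0$, put
\[
X_\rout=\{r\geq-\delta\},\qquad X_\rin=\{r\leq\delta\}.
\]
There are smooth families of domains $N^-_x\subset N_1$ for $x\in X_\rout$, and $N^+_x\supset N_1$ for $x\in X_\rin$, with the following properties. We write $C^\pm_x$ for the closure of the complement of $N^\pm_x$.
\begin{enumerate}
\item[(i)] If $|r(x)|\geq\delta$, then $N^\pm_x=N_1$ whenever it is defined. If $|r(x)|<\delta$, then $N^\pm_x$ agrees with $N_1$ outside the $\rho$-ball around $\varphi(\lambda(x))$.
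\item[(ii)] The sphere $L_{x,1}$ is disjoint from the outward conormal of $N^\pm_x$.
\item[(iii)] We have $\Gamma(N^-_x;S_x\otimes\cL)=0$ for every $x\in X_\rout$ and every local system $\cL$ on $N_1$. We have $\Gamma(C^+_x;S'_x)=0$ for every $x\in X_\rin$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth function $\beta\colon\partial N_1\times\partial N_1\to[0,1]$ which equals $1$ on the diagonal and vanishes on pairs at distance at least $\rho/2$. For $\lambda\in\partial N_0$ and small $s\in\R$, let $N_1(\lambda,s)$ be the domain obtained by moving each $y\in\partial N_1$ outward by $s\beta(\varphi(\lambda),y)$.

The preimage under $\vartheta_1$ of the outward conormal of $N_1(\lambda,s)$ is $C^1$-close to $\Lambda^+_{N_0}$. Hence it is the outward conormal of the normal graph of a function $w_{\lambda,s}$ on $\partial N_0$, with $w_{\lambda,0}=0$. Let $\alpha$ be the canonical contact form. It takes the value of the normal velocity on the variation of a conormal, and $\vartheta_1^*\alpha=c\,\alpha$ for a positive function $c$. It follows that
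\[
\frac{\partial}{\partial s}\Big|_{s=0}w_{\lambda,s}(\lambda)=\frac1{c(\lambda)}>0.
\]
Choose $s_0\in(0,\rho/2)$ so small that $w_{\lambda,s}(\lambda)$ is strictly increasing in $s\in[-s_0,s_0]$ for all $\lambda$. Then take $\delta$ smaller than the width of the collar and smaller than $\min_\lambda|w_{\lambda,\pm s_0}(\lambda)|$.

Let $\chi\colon\R\to[0,1]$ be a smooth function which equals $1$ on $(-\infty,0]$ and $0$ on $[\delta/2,\infty)$. For $|r(x)|\leq\delta$, put
\[
N^-_x=N_1\bigl(\lambda(x),-s_0\chi(r(x))\bigr),\qquad N^+_x=N_1\bigl(\lambda(x),s_0\chi(-r(x))\bigr),
\]
and extend by $N_1$ to the rest of $X_\rout$ and $X_\rin$, respectively. We have $N^-_x=N_1$ for $r(x)\geq\delta/2$, and $N^+_x=N_1$ for $r(x)\leq-\delta/2$. This gives (i), with the understanding that on the boundary levels $r=-\delta$ for $N^-_x$ and $r=\delta$ for $N^+_x$ the second alternative applies.

For $x$ in the collar, $L_{x,1}$ meets the outward conormal of $N_1(\lambda(x),s)$ if and only if $r(x)=w_{\lambda(x),s}(\lambda(x))$. Consider $N^-_x$. If $r(x)>0$, the right-hand side is at most $0$. If $-\delta\leq r(x)\leq0$, it is less than $-\delta$. So equality never holds. The case of $N^+_x$ is symmetric, and outside the collar $x\notin\partial N_0$. This proves (ii).

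The families extend to slightly larger open sets on which (ii) still holds. By Lemma \ref{lem-family}, the spectra in (iii) are locally constant in $x$. Every component of $X_\rout$ contains a point with $r(x)=\delta$, where the first spectrum is the stalk $\Phi(\cL_{N_1})_x$. Every component of $X_\rin$ contains a point with $r(x)=-\delta$, where the second spectrum is $\Phi'(\Sp_{C_1})_x$. Both stalks vanish by Lemma \ref{lem-Phi}.
\end{proof}

In what follows, property (i) is used in this form: $N^-_x=N_1$ for $r(x)\geq\delta$, $N^+_x=N_1$ for $r(x)\leq-\delta$, and for $|r(x)|\leq\delta$ both domains agree with $N_1$ outside the $\rho$-ball around $\varphi(\lambda(x))$.

Define closed subsets of $X\times Y$ by
\[
U=\{x\in X_\rout,\ y\in N^-_x\},\qquad U'=\{x\in X_\rin,\ y\in C^+_x\}.
\]
Let $B$ be the fiber of $A_1\to(A_1)_U$, and let $B'$ be the fiber of $A'_1\to(A'_1)_{U'}$. Thus $B$ vanishes on $U$, and $B'$ vanishes on $U'$. By Lemma \ref{lem-dent}(iii),
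\[
\Gamma(U;A_1)=0,\qquad\Gamma(U';A'_1)=0.
\]
Hence $a$ and $a'$ lift to sections $b$ of $B$ and $b'$ of $B'$.

Next, define subsets of $X\times Y\times Y$ by
\begin{align*}
W_\rout&=\{x\in X_\rout,\ y\in N^-_x,\ y'\in C^-_x\},\\
W_\rin&=\{x\in X_\rin,\ y\in N^+_x,\ y'\in C^+_x\},\\
W&=(W_\rout\cup W_\rin)\setminus\{y=y'\}.
\end{align*}

\begin{lem}\label{lem-W}
The sheaf $B\boxtimes B'$ vanishes on $W$, and $\Gamma(W;A_1\boxtimes A'_1)=0$.
\end{lem}

\begin{proof}
On $W_\rout$ we have $(x,y)\in U$, and on $W_\rin$ we have $(x,y')\in U'$. This proves the first assertion.

Let $D$ be one of $W_\rout$, $W_\rin$ and
\[
W_\rout\cap W_\rin=\{|r(x)|\leq\delta,\ y\in N^-_x,\ y'\in C^+_x\}.
\]
It is a domain with corners whose interior is disjoint from $\{y=y'\}$. The $T^*(Y\times Y)$-component of an outward conormal of $D$ is $(\eta,-\eta')$, where each of $\eta,\eta'$ is zero or an outward conormal of $N^-_x$ or $N^+_x$. By ($\bigstar$) and Lemma \ref{lem-dent}(ii), no outward conormal of $D$ lies in $\ms(A_1\boxtimes A'_1)$. Applying (S3) twice gives
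\[
\Gamma(D\setminus\{y=y'\};A_1\boxtimes A'_1)\simeq\Gamma(\Int D;A_1\boxtimes A'_1)\simeq\Gamma(D;A_1\boxtimes A'_1).
\]
By proper base change and the K\"unneth formula, each stalk of the direct image of $(A_1\boxtimes A'_1)_D$ on $X$ is a tensor product of two spectra. One of the factors is $\Gamma(N^-_x;S_x)$ or $\Gamma(C^+_x;S'_x)$, which is zero. So the three spectra displayed above vanish. The Mayer--Vietoris sequence for the closed cover of $W$ gives the second assertion.
\end{proof}

\subsection{Invariance theorems}

\begin{thm}\label{thm-gauss}
Let $j_0\colon\partial N_1\to\R^n$ be the inclusion, and let $j_1=\varphi^{-1}\colon\partial N_1\to\R^n$. Then $d(\gamma_{j_0},\gamma_{j_1})=0$ in $\h(\tilde{\partial N_1})$.
\end{thm}

\begin{proof}
We apply Section \ref{sec-gauss} to $M=\partial N_1\subset Y$. Fix $Z$, $V_{j_0}$ and $V_{j_1}$. Then choose $\rho$ and $\delta$ in Lemma \ref{lem-dent} so small that $|y-y'|>2\rho$ on $Z$, and
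\begin{equation}\label{eq-support}
\{(x,y)\in X\times M\mid|r(x)|\leq\delta,\ |y-\varphi(\lambda(x))|\leq\rho\}\subset V_{j_1}.
\end{equation}

By Lemma \ref{lem-sections} and Proposition \ref{prop-vanishing}, the data $(A,A',a,a',\mu,h)$ restrict to a family of factorizations $\mathcal{F}_t$ on $M$, for $t\in[0,1]$. By Lemma \ref{lem-factorization}(i), they all determine the same component of $\cE$. At $t=0$ the sheaves are supported on the graph of $j_0$. By Lemmas \ref{lem-sections}(ii) and \ref{lem-factorization}(iii), the component is that of $\sigma_{j_0}([j_0])$.

We claim that $X\times Z\subset W$. Let $(x,y,y')\in X\times Z$.
\begin{itemize}
\item If $r(x)\geq\delta$, then $N^-_x=N_1$, so the point lies in $W_\rout$.
\item If $r(x)\leq-\delta$, then $N^+_x=N_1$, so the point lies in $W_\rin$.
\item If $|r(x)|<\delta$, then at least one of $y,y'$ is outside the $\rho$-ball around $\varphi(\lambda(x))$. Note that $M\subset C^-_x\cap N^+_x$. If $y$ is outside the ball, then $y\in N^-_x$ and the point lies in $W_\rout$. If $y'$ is outside the ball, then $y'\in C^+_x$ and the point lies in $W_\rin$.
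\end{itemize}
The same cases show that every point of $X\times M$ outside the set in (\ref{eq-support}) lies in $U\cup U'$. Hence the restriction of $B\otimes B'$ to $X\times M$ is supported in $V_{j_1}$.

Since $B\boxtimes B'$ vanishes on $W$, the section $b\boxtimes b'$ has a canonical null-homotopy $h_B$ there. Let $\mu_B$ be the composite of $B\otimes B'\to A_1\otimes A'_1$ with $\mu$. Then $(B,B',b,b',\mu_B,h_B)$ restricts to a factorization $\mathcal{F}$ on $M$.

The image of $h_B$ and the restriction of $h$ are two null-homotopies of $a\boxtimes a'$ on $W$. They are homotopic, because $\Gamma(W;A_1\boxtimes A'_1)=0$ by Lemma \ref{lem-W}. By Lemma \ref{lem-factorization}(ii), the factorizations $\mathcal{F}$ and $\mathcal{F}_1$ determine the same component of $\cE$. By Lemma \ref{lem-factorization}(iii), this is the component of $\sigma_{j_1}(e)$, where $e=\mu_B(b\otimes b')$. Lemma \ref{lem-criterion} finishes the proof.
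\end{proof}

Pulling back by $\varphi\times\varphi$ gives Theorem \ref{thm-3}. The same sheaves also control cohomology with local coefficients.

\begin{prop}\label{prop-local}
Let $\cL$ be a local system of abelian groups on $N_1$. There are a local system $F$ of spectra on $N_0$, an equivalence $F|_{\partial N_0}\simeq\varphi^*\cL$, and an isomorphism $H^*(N_1;\cL)\cong H^*(N_0;F)$, such that the composite
\[
H^*(N_1;\cL)\cong H^*(N_0;F)\to H^*(\partial N_0;\varphi^*\cL)
\]
is $\varphi^*$.
\end{prop}

\begin{proof}
Regard $\cL$ as a sheaf of Eilenberg--MacLane spectra, and put $F=\Phi(\cL_{N_1})$. It is a local system on $N_0$ by Lemma \ref{lem-Phi}. By Lemma \ref{lem-sections}(i) and the projection formula, $u\mapsto a\cdot p_Y^*u$ is an equivalence
\[
\Gamma(N_1;\cL)\to\Gamma(X\times N_1;A_1\otimes p_Y^*\cL)=\Gamma(N_0;F).
\]

Now restrict all sheaves to $\partial N_0\times N_1$. By Lemma \ref{lem-dent}(iii), the direct images on $\partial N_0$ do not change if we replace $A_1$ by $B$. In particular, $b$ trivializes $p_{X*}B$ by Lemma \ref{lem-Phi}. For small $\rho$, the sheaf $B$ is supported in a neighborhood $O$ of the graph of $\varphi$ which deformation retracts onto the graph, fiberwise over $\partial N_0$. On $O$ we have $p_Y^*\cL\cong p_X^*\varphi^*\cL$, and the classes $p_Y^*u$ and $p_X^*\varphi^*u$ agree. The projection formula gives
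\[
F|_{\partial N_0}\simeq p_{X*}B\otimes\varphi^*\cL\simeq\varphi^*\cL,
\]
and this equivalence sends $b\cdot p_Y^*u$ to $\varphi^*u$.
\end{proof}

\section{Proof of main results}\label{sec-main}

For a closed submanifold of codimension at least $2$, let $N$ be its closed tubular neighborhood of small radius $\epsilon$. The complement of $N$ is connected, and the Reeb flow for time $\epsilon$ carries the unit conormal bundle onto $\Lambda^+_N$. We use this to identify the unit conormal bundle with $\partial N$, and to apply Section \ref{sec-sheaf} to Legendrian isotopies of unit conormal bundles.

Throughout this section $k\geq1$, and $d=n-k$ is the codimension. The inequality $2n\geq3k+4$ is equivalent to $2d\geq k+4$, and it implies $d\geq3$.

\subsection{Legendrian isotopies covering the identity}

We need two lemmas in order to pass from $\partial N$ to $K$. They are proved in Appendix \ref{appendix}.

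\begin{lem}\label{lem-homotopy}
Let $\Lambda$ and $K$ be closed manifolds. Let $(q_t\colon\Lambda\to K)_{t\in[0,1]}$ be a smooth homotopy such that $q_0$ and $q_1$ are submersions. Put
\[
\mathcal{U}=\{(\lambda,\lambda',t)\mid q_t(\lambda)\neq q_t(\lambda')\},
\]
and let $\mathcal{U}_t$ be its slice at $t$. If a class in $\h(\mathcal{U})$ vanishes on $\mathcal{U}_1$, then it vanishes on $\mathcal{U}_0$.
\end{lem}

\begin{lem}\label{lem-injective}
Let $K\subset\R^n$ be a closed submanifold of dimension $k$ and codimension $d$, where $k+1<2d$. Let $p\colon\Lambda_K\to K$ be the projection. Then
\[
(p\times p)^*\colon\h(\tilde K)\to\h\bigl((p\times p)^{-1}(\tilde K)\bigr)
\]
is injective.
\end{lem}

\begin{thm}\label{thm-marked}
Let $2n\geq3k+4$. Two embeddings $f_0,f_1$ of a closed $k$-manifold $K$ into $\R^n$ are isotopic if and only if there is a Legendrian isotopy from $\Lambda_{f_0}$ to $\Lambda_{f_1}$ which covers the identity.
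\end{thm}

\begin{proof}
An isotopy of embeddings lifts to such a Legendrian isotopy. For the converse, let $N_i$ be the tubular neighborhood of $f_i(K)$, and put $\Lambda=\partial N_0$. Let $\hat\gamma_0$ be the Gauss map of the inclusion of $\Lambda$, and let $\hat\gamma_1$ be the Gauss map of $\varphi\colon\Lambda\to\partial N_1\subset\R^n$. By Theorem \ref{thm-gauss},
\[
d(\hat\gamma_1,\hat\gamma_0)=0.
\]

Choose a smooth homotopy $q_t$ from $q_0=p_{f_0}$ to $q_1=p_{f_1}\circ\varphi$, and define $\mathcal{U}$ as in Lemma \ref{lem-homotopy}. Normal disks over distinct points are disjoint. Shrinking them gives an equivariant homotopy from $\hat\gamma_i$ to $\gamma_{f_i}\circ(q_i\times q_i)$ on $\mathcal{U}_i$, for $i=0,1$.

Let $c\in\h(\mathcal{U})$ be the difference class of the two maps
\[
(\lambda,\lambda',t)\mapsto\hat\gamma_1(\lambda,\lambda'),\qquad(\lambda,\lambda',t)\mapsto\gamma_{f_1}(q_t(\lambda),q_t(\lambda')).
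\]
Then $c$ vanishes on $\mathcal{U}_1$. By additivity of the difference class,
\[
c|_{\mathcal{U}_0}=d(\hat\gamma_1,\hat\gamma_0)|_{\mathcal{U}_0}+(q_0\times q_0)^*d(\gamma_{f_0},\gamma_{f_1})=(q_0\times q_0)^*d(\gamma_{f_0},\gamma_{f_1}).
\]
Lemmas \ref{lem-homotopy} and \ref{lem-injective} give $d(\gamma_{f_0},\gamma_{f_1})=0$. Since $\dim\tilde K=2k\leq2n-4$, the two Gauss maps are equivariantly homotopic by Lemma \ref{lem-freudenthal}. Theorem \ref{thm-haefliger}(i) shows that $f_0$ and $f_1$ are isotopic.
\end{proof}

\begin{prop}\label{prop-sharp}
For every $l\geq1$, there are non-isotopic embeddings $f_0,f_1\colon S^{4l-1}\to\R^{6l}$ whose unit conormal bundles are joined by a Legendrian isotopy covering the identity.
\end{prop}

\begin{proof}
Let $f_0$ be the standard embedding, with tubular neighborhood $N_0$. By \cite{H2}, there is an embedding $f_1$ which is not isotopic to $f_0$. We may arrange that it differs from $f_0$ only inside a small ball in $\Int N_0$. Then $f_1$ is homotopic to $f_0$ in $N_0$.

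Let $N_1\subset\Int N_0$ be a thin tubular neighborhood of the image of $f_1$. Since the codimension is at least $3$, the manifold $N_0\setminus\Int N_1$ is a simply connected $h$-cobordism. Its dimension is at least $6$, so it is a product. Hence $\partial N_0$ is isotopic to $\partial N_1$ inside $N_0$, and the outward conormals form a Legendrian isotopy. As maps from $\partial N_0$ to $N_0$, we have
\[
f_0\circ p_{f_0}\simeq\varphi\simeq f_1\circ p_{f_1}\circ\varphi\simeq f_0\circ p_{f_1}\circ\varphi.
\]
The map $f_0\colon S^{4l-1}\to N_0$ is a homotopy equivalence, so $p_{f_0}\simeq p_{f_1}\circ\varphi$.
\end{proof}

\subsection{Arbitrary Legendrian isotopies}

Let $K_0,K_1\subset\R^n$ be closed $k$-dimensional submanifolds with tubular neighborhoods $N_0,N_1$. The next proposition is not restricted to the metastable range.

\begin{prop}\label{prop-reembed}
Assume that $d\geq3$, that $K_0$ has a nowhere vanishing normal vector field, and that $\Lambda_{K_0}$ is Legendrian isotopic to $\Lambda_{K_1}$. Then there is an embedding $g\colon K_0\to\Int N_1$ which is a homotopy equivalence, and whose Gauss map is equivariantly homotopic to that of the inclusion $K_0\subset\R^n$.
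\end{prop}

\begin{proof}
The normal vector field gives a section $s\colon K_0\to\partial N_0$, which is isotopic in $\R^n$ to the inclusion of $K_0$. Put $g=\varphi\circ s$. Pulling back Theorem \ref{thm-3} by $s\times s$ gives $d(\gamma_s,\gamma_g)=0$. Lemma \ref{lem-freudenthal} then gives the assertion on Gauss maps.

Since $d\geq3$, the maps $s\colon K_0\to\partial N_0$ and $\partial N_1\to N_1$ induce bijections on components and isomorphisms on fundamental groups. Hence so does $g\colon K_0\to N_1$. Let $\cL$ be a local system of abelian groups on $N_1$. By Proposition \ref{prop-local}, the map $g^*$ is the composite
\[
H^*(N_1;\cL)\cong H^*(N_0;F)\xrightarrow{s^*}H^*(K_0;s^*F)\cong H^*(K_0;g^*\cL).
\]
It is an isomorphism, because $s\colon K_0\to N_0$ is a homotopy equivalence and $F$ is locally constant. By Whitehead's theorem, $g$ is a homotopy equivalence. Finally, we push $g$ into the interior of $N_1$ along a collar.
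\end{proof}

\begin{thm}\label{thm-unmarked}
Assume that $2n\geq3k+4$ and that $K_0$ has a nowhere vanishing normal vector field.
\begin{enumerate}
\item[(i)] Suppose that every homotopy equivalence $K_0\to K_1$ is homotopic to a diffeomorphism. Then $\Lambda_{K_0}$ and $\Lambda_{K_1}$ are Legendrian isotopic if and only if $K_0$ and $K_1$ are isotopic.
\item[(ii)] Suppose that the fundamental group of each component of $K_0$ has trivial Whitehead group. Then $\Lambda_{K_0}$ and $\Lambda_{K_1}$ are Legendrian isotopic if and only if $N_0$ and $N_1$ are ambient isotopic.
\end{enumerate}
\end{thm}

\begin{proof}
The ``if'' parts follow by lifting the isotopies. Assume that $\Lambda_{K_0}$ and $\Lambda_{K_1}$ are Legendrian isotopic, and take $g$ from Proposition \ref{prop-reembed}. By Theorem \ref{thm-haefliger}(i), it is isotopic in $\R^n$ to the inclusion of $K_0$.

In case (i), the embedding $g$ is homotopic in $\Int N_1$ to a diffeomorphism onto $K_1$. By Theorem \ref{thm-haefliger}(ii), applied to each component, it is isotopic to that diffeomorphism.

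In case (ii), suppose first that $n\leq5$. Then $k\leq2$, so the hypothesis of (i) holds and we are done. Let $n\geq6$, and let $N'\subset\Int N_1$ be a tubular neighborhood of $g(K_0)$. It is ambient isotopic to $N_0$. Since $d\geq3$, the fundamental groups of $\partial N'$, $N_1\setminus\Int N'$ and $\partial N_1$ map isomorphically to those of $N_1$. By excision and duality with local coefficients, $N_1\setminus\Int N'$ is an $h$-cobordism. It is a product by the $s$-cobordism theorem. Hence $N'$ is ambient isotopic to $N_1$.
\end{proof}

\subsection{Examples}\label{subsec-examples}

\begin{lem}\label{lem-normal}
If $2n\geq3k+4$, then every stably parallelizable closed $k$-dimensional submanifold $K\subset\R^n$ has a nowhere vanishing normal vector field.
\end{lem}

\begin{proof}
Let $\nu$ be the normal bundle. Since $k\leq2d-3$, the connectivity estimate in the proof of Lemma \ref{lem-freudenthal}, with $d$ in place of $n$, shows that $\nu$ has a nowhere vanishing section if its zero section represents $0$ in $\pi_0\Gamma(K;S^\nu)$. A stable trivialization of $\nu$ identifies this class with the pullback of the stable cohomotopy Thom class by the zero section $K\to N/\partial N$. This map factors through the collapse map $\R^n\to N/\partial N$, so it is null-homotopic.
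\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-1}]
Let $K_0,K_1$ be diffeomorphic to $K$ and have Legendrian isotopic unit conormal bundles. Write $p_i\colon\Lambda_{K_i}\to K_i$ for the projections.

Suppose that $K$ is flat or hyperbolic. Since $d\geq3$, the maps $p_i$ are isomorphisms on $\pi_1$, so $\varphi$ induces an isomorphism $\pi_1(K_0)\to\pi_1(K_1)$. By the theorems of Bieberbach, Dehn--Nielsen and Mostow, it is induced by a diffeomorphism $\psi\colon K_0\to K_1$, up to conjugation. As $K_1$ is aspherical, $p_1\circ\varphi$ is homotopic to $\psi\circ p_0$. Theorem \ref{thm-marked} applies to the inclusion of $K_0$ and to $\psi$.

If $K$ is a union of spheres, apply Lemma \ref{lem-normal} and Theorem \ref{thm-unmarked}(i).

For the last assertion, embeddings $S^k\sqcup S^k\to\R^n$ are classified in this range by their linking class in $\pi^s_{2k-n+1}$ \cite{H4}. Reparametrizing or exchanging the components changes this class at most by a sign, and a reflection of one component reverses the sign.
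\end{proof}

\appendix

\section{Appendix}\label{appendix}

In this appendix, $\zeta$ also denotes $\R^n$ with the involution $-1$. We use Poincar\'e duality for cohomology with coefficients in local systems of spectra (see \cite{CJ}). If a closed manifold $P$ has an involution which is free off an invariant closed submanifold $D$, it gives
\begin{equation}\label{eq-duality}
\Gamma\bigl((P\setminus D)/(\Z/2);\mathcal{F}\bigr)\simeq C_*(P,D;\mathcal{F}\otimes S^{-TP})_{h\Z/2}
\end{equation}
for every equivariant local system $\mathcal{F}$ on $P$. Here $C_*$ denotes the homology spectrum, and the subscript $h\Z/2$ denotes homotopy orbits.

\subsection{Proof of Lemma \ref{lem-homotopy}}\label{subsec-A1}

Put $P=\Lambda\times\Lambda$. For equivariant maps $P''\to P'\to P$, write
\[
\HH(P',P'')=\pi_1C_*(P',P'';S^{\zeta-TP})_{h\Z/2}.
\]
For $i=0,1$, the set $D_i=P\setminus\mathcal{U}_i$ is a closed submanifold, because $q_i$ is a submersion. By (\ref{eq-duality}), we have $\h(\mathcal{U}_i)\cong\HH(P,D_i)$.

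Fix a Riemannian metric on $K$. Let $O\subset P\times[0,1]$ be the set where the distance from $q_t(\lambda)$ to $q_t(\lambda')$ is at most $\epsilon$. We take $\epsilon$ smaller than the injectivity radius and generic, so that the closure $\mathcal{U}'$ of the complement of $O$ is a compact manifold with corners, contained in $\mathcal{U}$.

Let $c\in\h(\mathcal{U})$, and let $c_i\in\HH(P,D_i)$ be the dual of $c|_{\mathcal{U}_i}$. The Poincar\'e dual of $c|_{\mathcal{U}'}$ is a relative homology between $c_0$ and $c_1$. Thus $c_0$ and $c_1$ have the same image in $\HH(P\times[0,1],O)$. It remains to show that
\begin{equation}\label{eq-inclusion}
\HH(P,D_0)\to\HH(P\times[0,1],O)
\end{equation}
is injective.

Let $D^h$ be the space of triples $(\lambda,\lambda',\omega)$, where $\omega$ is a path in $K$ from $q_0(\lambda)$ to $q_0(\lambda')$. The involution exchanges the two points and reverses the path. The inclusion $D_0\to D^h$ by constant paths is equivariant. It is a homotopy equivalence, because $q_0$ is a fiber bundle.

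Given $(\lambda,\lambda',t)\in O$, follow the homotopy from $q_0(\lambda)$ to $q_t(\lambda)$, then the shortest geodesic to $q_t(\lambda')$, and then the homotopy backward to $q_0(\lambda')$. This defines an equivariant map $O\to D^h$ over $P$ which extends the inclusion of $D_0\times\{0\}$. The induced map
\[
\HH(P\times[0,1],O)\to\HH(P,D^h)\cong\HH(P,D_0)
\]
is a left inverse of (\ref{eq-inclusion}). \qed

\subsection{Proof of Lemma \ref{lem-injective}}\label{subsec-A2}

Let $\nu$ be the normal bundle of $K$, and let $p\colon S(\nu)\to K$ be its sphere bundle. Dualizing the cofiber sequence $S(\nu)_+\to\Sp\to S^\nu$ over $K$ and tensoring with $S^\nu$, we get a cofiber sequence of local systems
\[
\Sp\xrightarrow{z}S^\nu\xrightarrow{\iota}E,\qquad E=S^\nu\otimes p_*\Sp,
\]
where $z$ is the zero section.

In this subsection, $\boxtimes$ is the external product on $K\times K$. For an equivariant local system $\mathcal{F}$ on $K\times K$, we have a cofiber sequence
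\[
C_\Delta(\mathcal{F})\to C(\mathcal{F})\to\bar C(\mathcal{F})
\]
of the homology spectra of $\Delta_K$, of $K\times K$ and of the pair. Put $\Theta=\bar C(S^\nu\boxtimes S^\nu)$. There is an equivariant equivalence
\[
S^{\zeta-T(K\times K)}\simeq\Sigma^{-n}S^\nu\boxtimes S^\nu.
\]
By (\ref{eq-duality}), the map $(p\times p)^*$ is therefore
\[
(\iota\boxtimes\iota)_*\colon\pi_{n+1}\Theta_{h\Z/2}\to\pi_{n+1}\bar C(E\boxtimes E)_{h\Z/2}.
\]
Let $\cQ$ be the fiber of $\iota\boxtimes\iota$. We must show that $\bar C(\cQ)\to\Theta$ is zero on the homotopy groups of homotopy orbits. We use three observations.

\begin{enumerate}
\item[(a)] The zero section $K\to N/\partial N$ factors through $\R^n$, so $z$ induces the null map on homology spectra. Hence $C_*(K;S^\nu)\to C_*(K;E)$ has a retraction. Its tensor square is an equivariant retraction of $C(S^\nu\boxtimes S^\nu)\to C(E\boxtimes E)$. It follows that $C(\cQ)\to C(S^\nu\boxtimes S^\nu)$ is equivariantly null. So $\bar C(\cQ)\to\Theta$ factors equivariantly as
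\[
\bar C(\cQ)\xrightarrow{\partial}\Sigma C_\Delta(\cQ)\xrightarrow{\ell}\Theta,
\]
where $\partial$ is the connecting map.

\item[(b)] The local system $\cQ$ is the pushout of $\Sp\boxtimes S^\nu\leftarrow\Sp\boxtimes\Sp\to S^\nu\boxtimes\Sp$. So there is an equivariant cofiber sequence
\[
\Sp\to\cQ\to\cQ',\qquad\cQ'=(\Sp\boxtimes E)\oplus(E\boxtimes\Sp),
\]
where the involution exchanges the two summands of $\cQ'$. The map $C_\Delta(\cQ')_{h\Z/2}\to C(\cQ')_{h\Z/2}$ is the map $C_*(K;E)\to C_*(K\times K;\Sp\boxtimes E)$ induced by the diagonal. The second projection gives a retraction of it.

\item[(c)] The spectrum $\Theta$ is built from finitely many free $\Z/2$-cells of dimension at least $2d$. Hence its homotopy fixed point spectrum is $(2d-1)$-connected. The spectrum $\Sigma C_\Delta(\Sp)=\Sigma\Sigma^\infty K_+$ has trivial action and has cells of dimension at most $k+1<2d$. So every equivariant map $\Sigma C_\Delta(\Sp)\to\Theta$ is null.
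\end{enumerate}

Let $v$ be a homotopy class of $\bar C(\cQ)_{h\Z/2}$. The class $\partial v$ maps to zero in $C(\cQ)_{h\Z/2}$, and hence in $C(\cQ')_{h\Z/2}$. By (b), it maps to zero in $C_\Delta(\cQ')_{h\Z/2}$, so it comes from $C_\Delta(\Sp)_{h\Z/2}$. By (c), we have $\ell(\partial v)=0$. By (a), this is the image of $v$ in $\Theta_{h\Z/2}$. \qed

\end{document}
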